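\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{conj}[theo]{Conjecture}

\def\BC{{\mathbb{C}}}
\def\BR{{\mathbb{R}}}
\def\BP{{\mathbb{P}}}
\def\CG{{\mathcal{G}}}
\def\CM{{\mathcal{M}}}
\def\CS{{\mathcal{S}}}
\def\Id{\operatorname{Id}\nolimits}
\def\ad{\operatorname{ad}\nolimits}
\def\Re{\operatorname{Re}\nolimits}

\title[Shephard groups]{Non-positive curvature and the word problem
for all Shephard groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Shephard group is obtained from an Artin group by prescribing the orders
of the generators. We show that every Shephard group has a CAT(0) Deligne
complex, has solvable word problem, and satisfies the orbifold form of the
$K(\pi,1)$ conjecture. We determine its finite subgroups and, when the
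generators have finite order, decide whether it is a CAT(0) group.
Quotients of complex braid groups are treated at the same time, without
using any classification. The proof shrinks a branched cover of a sphere
through metrics of curvature one.
\end{abstract}

\maketitle

In \cite{B1}, Bessis compared the free group with its quotient by the squares
of the generators. He took this as the model for a uniform theory, meant to
solve the word problem and to provide classifying spaces, for two families
of groups $B$:
\begin{itemize}
\item[(a)] Artin groups of Coxeter systems $(W,S)$ of finite rank;
\item[(b)] braid groups of finite complex reflection groups $W$ whose
reflections have order $2$.
\end{itemize}
The present article pursues these aims for all the groups
$$G:=B/\langle\!\langle\, \sigma^{p(\sigma)} \mid \sigma
\text{ a braid reflection}\,\rangle\!\rangle ,$$
where $p$ is a conjugation-invariant function with values in
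$\{2,3,\dots,\infty\}$. They are called \emph{Shephard groups}. The extreme
cases are $W$ and $B$. The oldest intermediate examples are Coxeter's quotients
$B_m/\langle\!\langle\sigma_1^p\rangle\!\rangle$ of the classical braid groups
\cite{C}, and we know of no earlier solution of the word problem which covers
all of these. Since torsion destroys the positive monoid, Garside theory does
not apply. We use curvature instead, and in (b) we need not assume, as Bessis
does, that $W$ is well-generated.

For finite $W$, acting on $V$, we prove that the branched cover of $V/W$ with
group $G$ is CAT(0) (Theorem \ref{main}). In setting (a) we deduce that the
Deligne complex of $G$ is CAT(0) for the Moussong metric (Theorem
\ref{deligne}). In both settings, every finite subgroup of $G$ lies in a
finite parabolic subgroup, the natural orbifold with fundamental group $G$ is
aspherical (Corollaries \ref{corofinite} and \ref{corogeneral}), and the word
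problem is solvable (Theorem \ref{word}). In setting (a), when $p$ takes
finite values, $G$ is a CAT(0) group if and only if its spherical parabolic
subgroups are finite (Corollary \ref{classification}).

For $p=2$, Theorem \ref{deligne} is due to Moussong \cite{Mo}, whose work we
use. Goldman obtained it in most cases where the spherical parabolic
subgroups are finite \cite{G1}, and studied the two-dimensional groups
\cite{G2}. Hoda and Huang give a criterion for the contractibility of a
related complex, for even orders and tree diagrams \cite{HH}. For $p=\infty$,
Theorems \ref{main} and \ref{deligne} specialise to conjectures of Allcock
\cite{A}, Panov--Petrunin \cite{PP1} and Charney--Davis \cite{CD}; see
\cite{Ch,GH,PP1,PP2} for partial results. Asphericity for $p=\infty$ is due to
Deligne \cite{D} and Bessis \cite{B2} when $W$ is finite. It was recently
announced for all Artin groups in \cite{O}, by a method which does not cover
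Shephard groups.

We use the Dunkl metrics of Couwenberg, Heckman and Looijenga \cite{CHL}. The
main new fact is that, in suitable coordinates, these metrics \emph{decrease}
on the unit sphere as their parameter grows (Theorem \ref{shrink}). The
branched cover of the sphere then either becomes a round sphere or collapses,
according to whether $G$ is finite or not. A variant of the Cartan--Hadamard
theorem carries the CAT(1) property back to the initial metric.

\section{Branched covers}

Let $V$ be a Hermitian space of dimension $n$, and $W\subset U(V)$ a finite
reflection group whose reflections have order $2$. Let $V^\circ$ be the
complement of the mirrors, so that $B=\pi_1(V^\circ/W)$. We view $p$ as a
$W$-invariant function $H\mapsto p_H$ on mirrors; the value $\infty$ imposes
no relation.

\begin{defi}
Let $X^\circ$ be the Galois cover of $V^\circ/W$ with group $G=G(W,p)$, with
the length metric lifted from $V$. We denote its completion by $X=X(W,p)$.
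\end{defi}

By Steinberg's theorem, the stabiliser $W_y$ of $y\in V$ is generated by
reflections. Set $G_y:=G(W_y,p)$. A small ball around $y$ defines, up to
conjugacy, a morphism $G_y\to G$. The conjugates of its image are the
stabilisers of the points of $X$ above $y$, and are called \emph{parabolic
subgroups}. It is not clear \emph{a priori} that $G_y\to G$ is injective.

We say that $(W,p)$ is \emph{reduced} if $W$ is non-trivial and irreducible,
and $p_H\geq 3$ for all $H$. We then set
$$\tau:=\frac1n\sum_H\Big(1-\frac2{p_H}\Big).$$

\begin{lemma}
\label{reduction}
Let $W_+$ be generated by the reflections with $p_H\geq3$. There is an exact
sequence $1\to G(W_+,p)\to G\to W/W_+\to1$, and $X=X(W_+,p)$. Hence $X$ is the
product of a Euclidean space and of the spaces of some reduced pairs. If the
maps $G_y\to G$ are injective for these pairs, they are injective for $(W,p)$.
\end{lemma}

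\begin{proof}
The product of equations of the mirrors with $p_H=2$ is fixed by $W_+$ and
negated by the reflections in these mirrors, which therefore are not in $W_+$.
So, for such a mirror, $\sigma^2$ is a meridian in $V^\circ/W_+$, and killing
it amounts to filling the mirror in. This gives the exact sequence, and does
not change the completion. The last claim follows by comparing the sequences
for $W_y$ and $W$, since $W_y\cap W_+=(W_y)_+$ by Steinberg's theorem.
\end{proof}

\section{Dunkl metrics}

In Sections 2--4 the pair $(W,p)$ is reduced. The material of this section is
essentially in \cite{CHL}; see also \cite{dBP}. We give proofs because we need
to control the dependence on the parameter.

Let $\alpha_H$ be an equation of $H$, let $P_H$ be the orthogonal projection
on $H^\perp$, and $a_H:=(1-2/p_H)/\tau$. By Schur's lemma,
$\sum a_HP_H=\Id$. For $z\in V^\circ$, set
$$\Omega_z(v):=\sum_H a_H\frac{\alpha_H(v)}{\alpha_H(z)}P_H .$$
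Then $\Omega(v)w=\Omega(w)v$ and $\Omega_z(z)=\Id$. For $t\in[0,1]$, the
connection $\nabla:=d-t\Omega$ on the tangent bundle of $V^\circ$ is
$W$-invariant and torsion-free. It is flat by Kohno's criterion (see
\cite[\S2]{CHL}). We always write
$$\lambda:=1-t .$$

Let $y\neq0$. Decompose $V=L\oplus V_1\oplus\dots\oplus V_k$, where $L$ is
fixed by $W_y=W_1\times\dots\times W_k$ and $W_i$ is irreducible on $V_i$.
The operator $K:=\sum_{H\ni y}a_HP_H$ is zero on $L$ and is a scalar $a_i$ on
$V_i$. We have $0<a_i<1$: if $a_i=1$, then $V_i$ lies in all the other
mirrors and is $W$-stable. In particular $a_H<1$ if $n\geq2$. The invariant
$\tau$ of $(W_i,p)$ is $a_i\tau$. Let $\nabla^y=d-t\Omega^y$ be the product of
the trivial connection on $L$ and of the connections of the $W_i$ with
parameters $a_it$.

\begin{lemma}
\label{local}
There is a $W_y$-equivariant biholomorphism $\Phi_t$ from a neighbourhood of
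$y$ to a neighbourhood of $0$, analytic in $t\in[0,1]$, which has derivative
$\Id$ at $y$, preserves the mirrors through $y$ and carries $\nabla$ to
$\nabla^y$. It is isotopic to $z\mapsto z-y$ through equivariant maps
preserving these mirrors.
\end{lemma}

\begin{proof}
Write $z=y+u$. The form $\Omega-\Omega^y$ is holomorphic near $u=0$. We first
solve
$$dP=t\Omega^yP-tP\Omega,\qquad P(0)=\Id .$$
Contraction with the radial field $u$ expresses $(j-t\ad K)P_j$, where $P_j$
is the term of degree $j\geq1$, through terms of lower degree. The eigenvalues
of $t\ad K$ lie in $(-1,1)$, so there is a unique series solving the
contracted equation, and it converges uniformly in $t$ by the method of
majorants. The difference of the two sides of the full equation is a
covariantly closed $1$-form killed by the radial field. Its lowest homogeneous
term would lie in the kernel of some $j-t\ad K$ with $j\geq1$, so it vanishes.

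Thus $P$ intertwines $\nabla$ and $\nabla^y$. As $\nabla$ is torsion-free,
$P\,du$ is $\nabla^y$-closed. The same argument, with $j-tK$, gives a vector
field $Z=Z_0+O(|u|^2)$ such that $\nabla^yZ=P\,du$; here
$Z_0=(\Id-tK)^{-1}u$ satisfies $\nabla^yZ_0=du$. Taking residues, we see that
along a mirror $H$ the operator $P$ preserves $H$ and $Z$ lies in $H$.

For $0\leq s\leq1$, the field $-(\Id+s(P-\Id))^{-1}(Z-Z_0)$ is therefore
tangent to the mirrors, and it is $O(|u|^2)$. Let $\psi_s$ be its flow. Let
$F_s$ be the components of $Z_0+s(Z-Z_0)$ in a local $\nabla^y$-parallel
frame. Then $F_s\circ\psi_s$ does not depend on $s$. Since $F_0$ and $F_1$ are
affine coordinates for $\nabla^y$ and $\nabla$, we may take
$\Phi_t=\psi_1^{-1}$.
\end{proof}

\begin{lemma}
\label{irreducible}
Let $n\geq2$ and $0<t\leq1$. There is no non-zero parallel $1$-form on
$V^\circ$. There is no proper non-zero parallel subbundle, except $\BC z$ when
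$t=1$.
\end{lemma}

\begin{proof}
Near a generic point of $H$, Lemma \ref{local} splits the tangent bundle into
a tangential part, with trivial monodromy, and a normal line, with non-trivial
monodromy. Hence a global parallel vector field or $1$-form extends
holomorphically to $V$, by Hartogs' theorem. Its coefficients are homogeneous
of degree $t$, respectively $-t$. So there is no such form, and such a field
exists only for $t=1$. It is then linear and tangent to all mirrors, hence a
multiple of $z$ since $W$ is irreducible.

Let $\CS$ be a proper non-zero parallel subbundle. Near $H$, either it
contains the normal line or it is tangential. If it is tangential for all $H$,
its monodromy is trivial and $\CS=\BC z$. If it always contains the normal
line, its annihilator has trivial monodromy, which is impossible. Otherwise
there are non-orthogonal mirrors $H,H'$ of the first and second kind.

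If $n=2$, then $\CS$ is spanned by a homogeneous polynomial field $Z$, of
degree $d$, with no zero outside $0$. We have
$\nabla Z=-t(\sum' a_H\,d\alpha_H/\alpha_H)Z$, summed over the mirrors of the
first kind. Contraction with $z$ gives $d=t-t\sum'a_H<1$. So $Z$ is constant,
normal to $H$ and tangent to $H'$, a contradiction. If $n\geq3$, apply Lemma
\ref{local} at a generic point of $H\cap H'$. By the case $n=2$, $\CS$ contains
the factor $V_1$ or lies in the factor $L$, so $H$ and $H'$ are of the same
kind.
\end{proof}

\begin{lemma}
\label{form}
There are $W$-invariant parallel Hermitian forms $g_t$ on $V^\circ$, analytic
in $t\in[0,1]$, such that $g_0$ is the given form and $g_t>0$ for $t<1$. For
$0<t<1$, every parallel form is a multiple of $g_t$. If $n\geq2$, the kernel
of $g_1$ is $\BC z$.
\end{lemma}

\begin{proof}
If $n=1$, take $|z|^{-2t}|dz|^2$. Let $n\geq2$, let $R:B\to GL(V)$ be the
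monodromy on $V^\circ/W$, and let $R'(b):=(R(b)^*)^{-1}$. Both are analytic in
$t$ and reduce to the action of $W$ at $t=0$. Both send a braid reflection
$\sigma$ to an operator $1+(q-1)\Pi$, with $\Pi$ idempotent and with the same
$q=-e^{\pm i\pi a_Ht}$. Suppose they agree modulo $t^j$. Their discrepancy at
order $j$ is a $1$-cocycle. It vanishes on $\sigma^2$, because $q^2-1=O(t)$.
So it comes from a cocycle of the finite group $W$, and is a coboundary. Hence
$R$ and $R'$ are conjugate over $\BC[[t]]$.

The linear system $R(b)^*gR(b)=g$ thus has a non-zero formal solution, hence a
non-zero solution for each $t$. For $t<1$, $R$ is irreducible, so this
solution is unique up to a scalar and non-degenerate. We may choose it
Hermitian, analytic and nowhere zero on $[0,1]$. It is positive for $t<1$ by
continuity. At $t=1$ the field $z$ is parallel, so $g_1(\cdot,z)$ is a
parallel $1$-form, and Lemma \ref{irreducible} concludes.
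\end{proof}

Our forms are linear in the first variable. For $t<1$, set
$$x:=z/\lambda,\qquad \rho=r^2:=g(x,x).$$
We have $\nabla_vx=v$. Hence $g$ is a flat cone metric with radius $r$, and
$\partial\rho=g(\cdot,x)$. Also $g_{cz}=|c|^{-2t}g_z$ for $c\in\BC^*$. By
Lemma \ref{irreducible} for the $W_i$, near $y\neq0$ we have
\begin{equation}
\label{product}
g_t=\Phi_t^*\Big(q_t\oplus\bigoplus_i c_i(t)\,g^{(i)}_{a_it}\Big),
\end{equation}
where $q_t$ is a constant form on $L$ and $g^{(i)}$ is the metric of $W_i$.
Here $q_t$ and $c_i(t)$ are continuous on $[0,1]$, and $c_i(t)>0$. The field
$x$ corresponds to $(u_L+b_t,x_1,\dots,x_k)$, for some $b_t\in L$. So, after a
translation of $L$, the isometry $\Phi_t$ respects the cone structures. At
$t=1$ the field $z$ corresponds to the constant $y$, and $\ker q_1=\BC y$.

\section{An area theorem}

The following inequality is the source of the monotonicity.

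\begin{theo}
\label{area}
For $0\leq t<1$, $z\in V^\circ$ and $v\in V$,
$$|g_z(\Omega(v)v,z)|\leq g_z(v,v).$$
\end{theo}

There is equality if $n=1$, so let $n\geq2$. By continuity we may assume that
$t>0$, that $v\in V^\circ$, and that the line $z+sv$ meets the mirrors at
distinct points $s_H$. On this line, put $e(s):=g_{z+sv}(v,v)$. Writing
$\partial$ for $\partial/\partial s$, we have
\begin{equation}
\label{hessian}
\partial\bar\partial\rho=e,\qquad
\partial^2\rho=-\frac t\lambda\, g(\Omega(v)v,z+sv).
\end{equation}
By \eqref{product}, near $s_H$ the functions $e$ and $\rho$ have the form
$f_1+|s-s_H|^{-2ta_H}f_2$ and $f_3+|s-s_H|^{2-2ta_H}f_4$, with smooth $f_j$.
Near infinity, $e$ is $|s|^{-2t}$ times a smooth function of $1/s$. The next
lemma is modelled on the area theorem for univalent functions.

\begin{lemma}
For $s_0$ distinct from the $s_H$,
$$m(s_0):=\lim_{\varepsilon\to0}\int_{|s-s_0|>\varepsilon}
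\frac{e(s_0)-e(s)}{|s-s_0|^{2+2\lambda}}\,d^2s\ \geq\ 0 .$$
\end{lemma}

\begin{proof}
Assume $s_0=0$. For $V$-valued functions of $s$, set
$$\langle a,b\rangle:=|s|^{-2\lambda}g(a,b),\qquad
\|a\|^2:=\int_\BC\langle a,a\rangle,\qquad
D:=\partial-t\Omega(v)-\lambda/s .$$
Away from $0$ and the $s_H$, the operator $D$ commutes with $\bar\partial$,
and $\partial\langle a,b\rangle=\langle Da,b\rangle+
\langle a,\bar\partial b\rangle$.

The $Db$, for $b$ smooth with compact support away from these points, are
dense for $\|\cdot\|$. Indeed, a function $a$ of finite norm orthogonal to
them is holomorphic off these points. It is entire, because
$\langle\cdot,\cdot\rangle$ is locally bounded below. At infinity
$\langle a,a\rangle\geq c|s|^{-2\lambda-2t}|a|^2=c|s|^{-2}|a|^2$, so $a=0$.

Let $\omega:=v/s$; it has finite norm away from $0$. As $0<\lambda<1$, the
equation $Db_0=\omega$ has a holomorphic solution near $0$. Let $b$ be smooth,
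equal to $b_0$ near $0$, with compact support missing the $s_H$. Then
$$\langle Db,\omega\rangle=\partial\langle b,\omega\rangle,\qquad
\langle Db,Db\rangle-\langle\bar\partial b,\bar\partial b\rangle=
\bar\partial\langle Db,b\rangle-\partial\langle\bar\partial b,b\rangle .$$
Expand $\langle\omega-Db,\omega-Db\rangle$ and integrate over
$|s|>\varepsilon$. The boundary terms have the form
$\varepsilon^{-2\lambda}(c+O(\varepsilon^2))$, and the integral of
$\langle\omega,\omega\rangle$ is $c'\varepsilon^{-2\lambda}-m(0)+o(1)$. The
total is bounded, so the divergent terms cancel and
$$\|\omega-Db\|^2=\|\bar\partial b\|^2-m(0).$$
By density, the left side can be made arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{area}]
Written with symmetric second differences, the integral defining $m$ converges
absolutely. It is $O(|s-s_H|^{-2ta_H-2\lambda})$ near $s_H$ and $O(|s|^{-2})$
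at infinity. As $ta_H+\lambda<1$, we have $m\in L^\beta$ for $\beta>1$ close
to $1$. By Fubini's theorem, $m$ is a positive multiple of the distribution
$(-\Delta)^\lambda e$.

Let $k(s):=|s|^{-2t}$, the Riesz kernel of $(-\Delta)^{-\lambda}$, and let
$1/\beta'=1/\beta-\lambda$. Then $e\in L^{\beta'}$, and $k*m\in L^{\beta'}$ by
the Hardy--Littlewood--Sobolev inequality. For the right constant $c>0$, the
Fourier transform of $e-c\,k*m$ is supported at $0$. Hence $e=c\,k*m$.

Now $k=\lambda^{-2}\partial\bar\partial|s|^{2\lambda}$. Set
$k':=\lambda^{-2}\partial^2|s|^{2\lambda}$, so that $|k'|=(t/\lambda)k$. The
function $\partial^2\rho-c\,k'*m$ lies in $L^{\beta'}$ and is killed by
$\bar\partial$, so it vanishes. Since $m\geq0$, we get
$|\partial^2\rho|\leq(t/\lambda)e$, and \eqref{hessian} concludes.
\end{proof}

Near $t=1$ we need a better bound across the lines $\BC z$.

\begin{lemma}
\label{strict}
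There is $C$ such that $|g(\Omega(v)v,z)|\leq C\lambda\, g(v,v)$ whenever
$t<1$ and $g(v,z)=0$.
\end{lemma}

\begin{proof}
We may assume that $n\geq2$ and that $t$ is close to $1$. By Lemma \ref{form},
$\theta:=\partial\rho=g(\cdot,z)/\lambda$ is analytic up to $t=1$. So the
oscillation of $\rho$ on a compact subset of $V^\circ$ stays bounded, and
$\lambda\rho=\theta(z)$ has a constant limit $\mu$.

We claim that $\mu>0$. On a line $z+sv$ as above, $\rho$ is subharmonic, and
its Laplacian is bounded below near $s=0$ by a positive constant independent
of $t$. For large $R$, its mean on $|s|=R$ is thus at least
$\rho(z)+c\log R$, with $c>0$. By homogeneity, this mean is at most
$R^{2\lambda}(\rho(z)+C)$. Letting $t\to1$ gives $2\mu\log R\geq c\log R-C$,
whence the claim.

By homogeneity and compactness, it is enough to work near one point $y\neq0$.
Let $\hat g$ be the metric \eqref{product} with $q_t$ replaced by $g_0|_L$; it
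is positive up to $t=1$. In the coordinates $\Phi_t$, the form $\theta$
differs from $\vartheta_t:=q_t(\cdot,b_t)$ by a form whose $\hat g$-norm tends
to $0$ at $y$, uniformly in $t$. The linear form $\vartheta_t$ extends
continuously to $t=1$, as $\theta$ does, and $\vartheta_1(y)=\mu$. So
$q_1+|\vartheta_1|^2$ is positive definite. Near $y$, therefore, $\theta$ is
$\hat g$-bounded and $\hat g\leq Cg$ on $\ker\theta$.

It remains to show that $|\theta(\Omega(v)v)|\leq C\hat g(v,v)$. Set
$\Theta:=(\Phi')^{-1}\Phi''$, and let $v_i$ be the component of $\Phi'v$ in
$V_i$. Since $\Phi$ carries $\nabla$ to $\nabla^y$,
$$t\,\theta(\Omega(v)v)=\sum_i c_i\,ta_i\,
g^{(i)}(\Omega^{(i)}(v_i)v_i,x_i)-\theta(\Theta(v,v)).$$
The sum is bounded by Theorem \ref{area} for the $W_i$, because
$1-a_it\geq1-a_i>0$. So we only have to bound the $\hat g$-norm of $\Theta$.

Its square is plurisubharmonic off the mirrors, since $\Theta$ is holomorphic
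and $\hat g$ is flat. Near a generic point of $H$, $\hat g$ is comparable to
$|\alpha_H|^{-2ta_H}|d\alpha_H|^2+|dz|^2$. As $\Phi$ preserves $H$, we have
$\alpha_H(\Theta(v,v))=O(|\alpha_H(v)||v|+|\alpha_H(z)||v|^2)$. So the norm is
locally bounded there. Take a small complex disc centred at $y$ with boundary
in $V^\circ$. Its generic small translates meet the mirrors only at generic
points. The maximum principle on these discs gives a bound near $y$, uniform
in $t$.
\end{proof}

\section{Shrinking the sphere}

Let $\Sigma$ be the unit sphere of $g_0$, and
$\Sigma^\circ:=\Sigma\cap V^\circ$.

\begin{theo}
\label{shrink}
There are diffeomorphisms $\varphi_t$ of $V^\circ$, $0\leq t<1$, commuting
with $W$ and $U(1)$, with $\varphi_0=\Id$, such that
$\varphi_t^*g_t=dr^2+r^2h_t$, where $r=|z|$ and $h_t$ is a Riemannian metric
on $\Sigma^\circ$. Moreover:
\begin{itemize}
\item[(i)] $\big(\frac{1-t}{1-s}\big)^2h_s\leq h_t\leq h_s$ for $s\leq t$;
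\item[(ii)] $h_t\leq C(1-t)^{1/2}h_0$ for some constant $C$.
\end{itemize}
\end{theo}

\begin{proof}
Define $A$ by $\dot g=g(A\cdot,\cdot)$, the dot denoting $d/dt$.
Differentiating $\nabla g=0$ gives $\nabla_vA=-\Omega(v)-\Omega(v)^*$, with
the adjoint taken for $g$. Let $\varphi_t$ be the flow of
$$\xi:=-\tfrac12Ax-x/\lambda .$$
We have $\nabla_v\xi=-\frac12Av-\frac1{2\lambda}v+\frac12\Omega(v)^*x$. Hence
\begin{equation}
\label{variation}
(\dot g+\mathcal L_\xi g)(v,v)=
-\frac1\lambda\Big(g(v,v)-\Re g(\Omega(v)v,z)\Big).
\end{equation}
By Theorem \ref{area}, this lies between $-2g(v,v)/\lambda$ and $0$. Also
$\dot\rho=g(Ax,x)+2\rho/\lambda=-\xi\rho$, so the flow preserves the radius.
The field $x$ is in the kernel of the real bilinear form \eqref{variation},
and it is the gradient of $\rho/2$; so the flow preserves it too.

Assume for now that the flow is complete. Then $\varphi_t^*g_t$ has the stated
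form, and (i) holds. A vector tangent to a level set of $r$ is $v=icz+w$, with
$c$ real and $g(w,z)=0$, and
$g(\Omega(v)v,z)=-c^2g(z,z)+g(\Omega(w)w,z)$. By Lemma \ref{strict},
$\dot h\leq-h/2\lambda$ for $t$ near $1$, which gives (ii).

We prove completeness by induction on $n$, together with the following
statement.
\begin{itemize}
\item[$(*)$] The length metric of $g_t$ extends to a proper metric $d_t$ on
$V$, continuous in $(t,z,z')$. For $t>0$, no minimising geodesic has $0$ in
its interior.
\end{itemize}
For $n=1$ we have a cone of angle $2\pi\lambda$, and everything is clear. In
general, the first half of $(*)$ follows from \eqref{product} and induction
away from $0$, and from homogeneity at $0$.

Let $t>0$. A minimising geodesic which joins two points of $V^\circ$ and
avoids $0$ stays in $V^\circ$. Indeed, at its first point $y$ on a mirror, its
projection to the factor $V_1$ would be a non-constant geodesic through $0$.

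Let $z_t$ be a trajectory, of radius $r_0$, and let $w$ be a reflection. Set
$f(t):=d_t(z_t,wz_t)\leq2r_0$. If $t>0$ and $f(t)<2r_0$, a geodesic from $z_t$
to $wz_t$ is a compact subset of $V^\circ$, so it can be transported by the
flow for a short time. By \eqref{variation}, $f(t')\leq e^{C|t'-t|}f(t)$ for
$t'$ near $t$, where $C$ is uniform on compact subsets of $[0,1)$. This is
trivially true if $f(t)=2r_0$. As $f$ is continuous, $\log f$ is
$C$-Lipschitz. Hence $z_t$ cannot approach a mirror at any time in $[0,1)$,
and the flow is complete in both directions.

By (i), points of $\Sigma$ which are not antipodal are at $h_t$-distance less
than $\pi$. Antipodal points are joined by half of a $U(1)$-orbit, of length
$\pi\lambda$. This proves the second half of $(*)$.
\end{proof}

The metrics $h_t$ do not depend on the normalisation of $g_t$. So they are
invariant under all unitary automorphisms of $(W,p)$.

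\section{Short paths}

This section adapts ideas of Bowditch \cite{Bo}. Call a complete length space
$Y$ \emph{uniformly locally CAT(1)} if, for some $0<\varepsilon<\pi/2$, all
closed balls of radius $\varepsilon$ are convex and CAT(1). An
\emph{$\ell$-path} is an $\ell$-Lipschitz map $[0,1]\to Y$. An
\emph{$\ell$-homotopy} is a homotopy of $\ell$-paths with fixed ends. We use
freely that a space is CAT(1) if and only if its Euclidean cone is CAT(0)
\cite[II.3.14]{BH}.

\begin{lemma}
\label{straight}
Let $Y$ be uniformly locally CAT(1), and $\ell<\pi$. Every $\ell$-path is
$\ell$-homotopic to a unique local geodesic. If, for all $\ell<\pi$, any two
$\ell$-paths with the same ends are $\ell$-homotopic, then $Y$ is CAT(1).
\end{lemma}

\begin{proof}
Take an even $N\geq4$ with $\ell/N<\varepsilon/10$. Consider polygons
$(y_0,\dots,y_N)$ with given ends and sides at most $\ell/N$. An $\ell$-path
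is $\ell$-homotopic to its inscribed polygon. Let $T$ replace each odd vertex
by the midpoint of its neighbours, and then do the same for the even interior
vertices. Sliding the vertices along geodesics is an $\ell$-homotopy from $y$
to $Ty$. The fixed points of $T$ are the local geodesics.

Write $|a-b|$ for the distance between unit vectors in the cone over $Y$.
Suppose that $a,b,a',b'$ lie in one $\varepsilon$-ball, with
$d(a,b),d(a',b')\leq2\ell/N$. By convexity of the metric in the cone over this
ball, the midpoints $c$ of $a,b$ and $c'$ of $a',b'$ satisfy
$$|c-c'|\leq\frac{|a-a'|+|b-b'|}{2\cos(\ell/N)} .$$
Set $\delta(y,y'):=\max_{0<i<N}|y_i-y_i'|/\sin(i\pi/N)$. For nearby polygons,
it follows that
\begin{equation}
\label{contraction}
\delta(Ty,Ty')\leq\kappa\,\delta(y,y'),\qquad
\kappa:=\frac{\cos(\pi/N)}{\cos(\ell/N)}<1 .
\end{equation}
Joining $y$ to $Ty$ by a finite chain of nearby polygons, we see that $T^jy$
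converges geometrically to a local geodesic $\ell$-homotopic to $y$. By
\eqref{contraction} the limit is locally constant in $y$. This proves the
first claim.

Under the last hypothesis, points at distance less than $\pi$ are joined by a
unique local geodesic of length less than $\pi$, and by the first claim it is
minimising. If we move its ends slightly, we get a polygon $y$ with
$\delta(y,Ty)$ small. So, by \eqref{contraction}, the geodesic depends
continuously on its ends. Alexandrov's patchwork \cite[II.4.9]{BH} shows that
$Y$ is CAT(1).
\end{proof}

\begin{theo}
\label{CH}
Let $I$ be $[0,1)$, or $[0,\tau]$ with $\tau<1$. Let $(d_t)_{t\in I}$ be
uniformly locally CAT(1) metrics on $Y$, with
$\frac{1-t}{1-s}d_s\leq d_t\leq d_s$ for $s\leq t$. Assume that
\begin{itemize}
\item[(1)] either $I=[0,\tau]$ and $d_\tau$ is CAT(1);
\item[(2)] or $I=[0,1)$, $Y$ is simply connected, and $d_t/d_0\to0$ uniformly
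as $t\to1$.
\end{itemize}
Then every $d_s$ is CAT(1).
\end{theo}

\begin{proof}
Let $\gamma,\gamma'$ be $\ell$-paths for $d_s$ with the same ends, where
$0<\ell<\pi$. They are $\ell$-paths for all $d_t$ with $t\geq s$, and they are
$\ell$-homotopic for one of them. In case (1), take $t=\tau$ and use Lemma
\ref{straight}. In case (2), inscribing polygons in a homotopy gives a
homotopy through uniformly Lipschitz paths, and we take $t$ close to $1$.

Suppose that they are $\ell$-homotopic for $d_t$. Let $s\leq t'<t$ be such
that $\ell':=\ell(1-t')/(1-t)<\pi$. For $d_{t'}$, they are $\ell'$-homotopic,
and each is $\ell$-homotopic to a local geodesic. By uniqueness these local
geodesics coincide. So $\gamma$ and $\gamma'$ are $\ell$-homotopic for
$d_{t'}$. We reach $s$ in finitely many steps, and apply Lemma \ref{straight}.
\end{proof}

\section{Finite reflection groups}

\begin{theo}
\label{main}
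Let $W$ be a finite complex reflection group whose reflections have order $2$,
and let $p$ be arbitrary.
\begin{itemize}
\item[(1)] The maps $G_y\to G$ are injective.
\item[(2)] The space $X$ is CAT(0).
\item[(3)] If $(W,p)$ is reduced and $\tau<1$, then $G$ is finite. If it is
reduced and $\tau\geq1$, the full twist has infinite order in $G$.
\end{itemize}
\end{theo}

For $B_m$, the condition $\tau<1$ is Coxeter's $\frac1m+\frac1p>\frac12$. The
case $\tau<1$ of (3) corresponds to the elliptic case of \cite{CHL}.

\begin{proof}
By Lemma \ref{reduction}, assume that $(W,p)$ is reduced. Let
$I:=[0,\tau]\cap[0,1)$. Let $Y^\circ$ be the cover of $\Sigma^\circ/W$ with
group $G$. By Theorem \ref{shrink}, its completions for the $h_t$ are a single
space $Y$ with bi-Lipschitz equivalent metrics. The cone over $(Y,h_t)$ is the
completion $X_t$ of $X^\circ$ for $g_t$. We prove (1) and (3) by induction on
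$n$, together with: \emph{$X_t$ is CAT(0) for all $t\in I$, and $X_\tau$ is a
Euclidean space if $\tau<1$.}

If $n=1$, then $X_t$ is a cone of angle $p\pi(1-t)\geq2\pi$, with equality for
$t=\tau$. Let $n\geq2$. For $y\neq0$ and $t\leq\min(\tau,1)$, the parameter
$a_it$ belongs to the interval of $(W_i,p)$. So the space
$$X^y_t:=\prod_i X(W_i,p)_{a_it},$$
with factors scaled as in \eqref{product}, is CAT(0). The group $G_y$ acts
faithfully on every ball around its apex.

{\bf Injectivity when $\tau<1$.} Here $G_y$ is finite and $L\times X^y_\tau$
is Euclidean. By \eqref{product}, $(\Sigma/W,h_\tau)$ is a compact Riemannian
orbifold of constant curvature $1$ and dimension at least $3$, with local
groups $G_y$. Such an orbifold is the quotient of the round sphere by its
fundamental group \cite[III.$\CG$.1]{BH}. This group is $G$, since the
singular locus is the discriminant and the generic local groups are cyclic of
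orders $p_H$. So $G$ is finite, the $G_y$ inject, and $X_\tau$ is Euclidean.

{\bf Injectivity when $\tau\geq1$.} By Lemma \ref{form}, $g_1$ descends to a
flat metric on $\BP(V^\circ)$. Let $L'$ be a hyperplane of $L$ not containing
$y$. The hypersurface $\Phi_1^{-1}(L'\oplus\bigoplus V_i)$ is transverse to
$\BC y$. By \eqref{product}, a small ball around the apex of the CAT(0) space
$(L',q_1)\times X^y_1$ is thus a branched cover of a neighbourhood of $[y]$ in
$\BP(V)/W$.

Consider the groupoid $\CG$ of germs of isometries between these balls which
commute with the projections to $\BP(V)/W$. By (1) for the $W_i$, a small
neighbourhood of any point above $[y']$ is the completion of the cover defined
by $\ker(B(W_{y'})\to G_{y'})$. This cover is Galois over the corresponding
neighbourhood in the orbifold $\BP(V^\circ)/W$. So two points with the same
projection are equivalent under $\CG$, and every germ in $\CG$ between points
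close to them extends to balls around them. Hence $\CG$ is Hausdorff, with
compact orbit space $\BP(V)/W$.

By Haefliger's theorem \cite[III.$\CG$.2.15]{BH}, a connected, Hausdorff and
complete groupoid of local isometries of a locally CAT(0) space is
developable. Thus the isotropy groups of $\CG$, which contain the $G_y$,
inject in $\pi_1(\CG)$. The projection $V^\circ/W\to\BP(V^\circ)/W$ induces a
morphism $B\to\pi_1(\CG)$, whose restriction to $B(W_y)$ is
$B(W_y)\to G_y\hookrightarrow\pi_1(\CG)$. Taking $y$ generic in a mirror, we
see that it factors through $G$. This proves (1).

{\bf Curvature.} Let $t\in I$. By (1) and \eqref{product}, $X_t$ is isometric
to $L\times X^y_t$ near any point above $y$, compatibly with the cone
structures. So $(Y,h_t)$ is locally CAT(1), and uniformly so because $Y/G$ is
compact.

If $\tau<1$, we apply case (1) of Theorem \ref{CH}. Let $\tau\geq1$. Small
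balls of $Y$ are contractible and meet $Y^\circ$ in dense connected subsets,
so $\pi_1(Y^\circ)$ surjects on $\pi_1(Y)$. The former is generated by the
$\sigma^{p(\sigma)}$, which are freely homotopic to arbitrarily short loops.
So $Y$ is simply connected, and case (2) applies by Theorem \ref{shrink}. In
both cases $X_t$ is CAT(0).

Finally, let $\tau\geq1$. If the full twist had finite order $j$, a
$U(1)$-orbit would lift to a closed local geodesic of $(Y,h_t)$ of length
$2\pi j(1-t)$. For $t$ close to $1$, this is impossible in a CAT(1) space.
\end{proof}

Let $X^f$ be the open set of points of $X$ with finite stabiliser. By the
proof above, it is a manifold.

\begin{coro}
\label{corofinite}
The manifold $X^f$ is contractible. Every finite subgroup of $G$ lies in a
finite parabolic subgroup.
\end{coro}

\begin{proof}
We use induction on the rank; both claims are clear if $G$ is finite. For the
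first one, we may assume that $(W,p)$ is reduced with $\tau\geq1$. A compact
subset of $Y$ lies in a ball of radius $1$ for some CAT(1) metric $h_t$. So
$Y$, and the complement $X^*$ of the apex in $X$, are weakly contractible.
Each point of $X^*$ has a basis of contractible balls whose intersections with
$X^f$ are homotopy equivalent to $\prod X(W_i,p)^f$, hence contractible. By
\cite[Theorem 6]{Mc}, the inclusion $X^f\subset X^*$ is then a weak
equivalence.

Let $F$ be a finite subgroup of an infinite $G$. It permutes the reduced
factors of $X$, and one of them, with link $Y_1$, has $\tau\geq1$. The
stabiliser of this factor in $F$ has an orbit in $Y_1$ of diameter less than
$\pi/2$ for some $h_t$, so it fixes a point of $Y_1$ \cite[II.2.7]{BH}.
Transport this point by $F$ to the factors in the same orbit, and take the
apex in the others. We get a fixed point of $F$ whose stabiliser is a
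parabolic subgroup of smaller rank.
\end{proof}

{\bf \flushleft Example.} Consider the monic polynomials of degree $m$ with no
root of multiplicity $6$ or more, as an orbifold with cone order $3$ along the
discriminant. This orbifold is aspherical, with fundamental group
$B_m/\langle\!\langle\sigma_1^3\rangle\!\rangle$. For $p=4$ or $5$ the
excluded multiplicities start at $4$, and for $6\leq p<\infty$ at $3$.

\section{Arbitrary Coxeter systems}

We turn to setting (a). For $T\subseteq S$, let $G_T$ be the Shephard group of
$(W_T,T)$. We call $T$ \emph{spherical} if $W_T$ is finite. Let
$K\subset V_\BR$ be the closed fundamental chamber. For $u\in K$, let $S(u)$
be the set of elements of $S$ fixing $u$. The set
$N_T:=W_T\cdot\{u\in K\mid S(u)\subseteq T\}$ is open and convex when $T$ is
spherical.

If $W$ is finite, let $C_S$ be the quotient of $G\times K$ which identifies
$(g,u)$ with $(gh,u)$ for $h\in G_{S(u)}$. It is a complete piecewise
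Euclidean cone, and we denote its link by $\Lambda_S$. In type $A$, with
$p=\infty$, this link is the order complex of the proper part of the lattice
of non-crossing loops of \cite{B1}.

\begin{lemma}
\label{real}
If $W$ is finite, $C_S$ embeds isometrically in $X$. Hence $\Lambda_S$ is
CAT(1).
\end{lemma}

\begin{proof}
Lift the interior of $K$ to $X^\circ$, and extend by continuity and
equivariance. This defines a $1$-Lipschitz map $C_S\to X$, since each
generator fixes the lift of its wall. It is enough to find a $1$-Lipschitz
left inverse.

Let $O$ be the set of $u+iv$ such that $u\in K$ and the simple roots of $S(u)$
are positive on $v$. It is convex, and it is a strict fundamental domain for
$W$ on $V^\circ$. We lift it to $X^\circ$, and map $g\cdot(u+iv)$ to $(g,u)$.

Let $z=u+iv\in O$ and $T:=S(u)$. The convex set $O\cap(N_T+iV_\BR)$ is a
fundamental domain for $W_T$ on the regular part of $N_T+iV_\BR$, and the
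fundamental group of the quotient is the Artin group generated by $T$. So any
$z'\in X^\circ$ close to $z$ is $h\cdot(u'+iv')$, with $h\in G_T$ and
$u'+iv'\in O$. Its image is at distance at most $|u-u'|\leq d(z,z')$ from
$(h,u)=(1,u)$. The map is therefore $1$-Lipschitz, and extends to $X$.
\end{proof}

The \emph{Deligne complex} $D$ of $G$ is the order complex of the poset of
cosets of the images of the $G_T$, for $T$ spherical. The quotient $D/G$ is
the chamber of the Davis complex of $W$. Moussong's piecewise Euclidean metric
on this chamber defines a metric on $D$ \cite[\S4.4]{CD}.

\begin{theo}
\label{deligne}
For any Coxeter system of finite rank and any $p$, the spherical $G_T$ inject
in $G$, and $D$ is CAT(0).
\end{theo}

\begin{proof}
We follow the reduction of Charney and Davis. By Theorem \ref{main}(1), the
spherical $G_T$ form a simple complex of groups over the Davis chamber, with
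direct limit $G$. Near the vertex $T$, the chamber is the product of the
fundamental cone of $W_T$ and of the cone over the link of $T$ in the nerve of
$(W,S)$. This link is CAT(1) by \cite{Mo}. In the local development, the first
factor is replaced by $C_T$. By Lemma \ref{real}, the complex of groups is
non-positively curved. So it is strictly developable, with CAT(0) development
\cite[II.12.28]{BH}.
\end{proof}

Let $U$ be the interior of the Tits cone. Let $\CM\subseteq(U+iV_\BR)/W$ be
the set of orbits of points $z$ such that $G(W_z,p)$ is finite. It is an
orbifold, with charts in the spaces $X(W_z,p)$. For $p=\infty$, it is the
space of the $K(\pi,1)$ conjecture.

\begin{coro}
\label{corogeneral}
The orbifold $\CM$ is aspherical, with fundamental group $G$. Every finite
subgroup of $G$ is conjugate into a finite $G_T$.
\end{coro}

\begin{proof}
For spherical $T$, let $\CM_T$ be the open part of $\CM$ coming from
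$N_T+iV_\BR$. These sets cover $\CM$, and $\CM_T\cap\CM_{T'}=\CM_{T\cap T'}$.
Shrinking $N_T+iV_\BR$ towards a fixed point of $W_T$, we see from Corollary
\ref{corofinite} that $\CM_T$ is an orbifold $K(G_T,1)$. So the classifying
space of $\CM$ is the homotopy colimit of the $K(G_T,1)$, that is,
$EG\times_GD$. As $D$ is contractible, this is a $K(G,1)$.

A finite subgroup fixes a point of $D$, so it is conjugate into a spherical
$G_T$, and Corollary \ref{corofinite} applies.
\end{proof}

\begin{coro}
\label{classification}
Assume that $p$ takes finite values. The following are equivalent:
\begin{itemize}
\item[(i)] $G$ acts properly and cocompactly by isometries on a CAT(0) space;
\item[(ii)] $G$ acts properly by semisimple isometries on a CAT(0) space;
\item[(iii)] $G_T$ is finite for every spherical $T$.
\end{itemize}
\end{coro}

\begin{proof}
The action on $D$ shows that (iii) implies (i), and (i) implies (ii). If a
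spherical $G_T$ is infinite, its full twist is central of infinite order, by
Lemma \ref{reduction} and Theorem \ref{main}(3). Under (ii), translation along
the axes of this element is a non-zero morphism $G_T\to\BR$
\cite[II.6.8]{BH}. But $G_T$ is generated by elements of finite order.
\end{proof}

\section{The word problem}

The actions above are usually not proper, and for finite $W$ the whole group
fixes the apex of $X$. So the word problem is not a formal consequence of
non-positive curvature. We solve it by running the proof of Theorem \ref{CH}
as an algorithm.

We name points of $X^\circ$ by polygonal paths in $V^\circ$ which start at a
base point and have algebraic vertices. A metric is \emph{computable} if the
distance between two named points can be found to any prescribed accuracy. In
a CAT(1) ball of radius less than $\pi/2$ with computable metric, midpoints
can also be found to any accuracy: search for a named point whose distances to
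both ends are close enough to half of their distance.

\begin{lemma}
\label{computable}
For a reduced pair, the metric of $X_t$ is computable, uniformly in the
rational parameter $t\in I$.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=1$ being explicit. All our analytic data
can be computed to any accuracy. The monodromy is that of a linear
differential equation with algebraic coefficients. Once normalised at the base
point, $g_t$ and $\dot g_t$ are the unique solutions of linear systems. The
maps $\Phi_t$ and $\varphi_t$ come from power series with explicit majorants
and from ordinary differential equations.

For a given $t$, enumerate charts \eqref{product} centred at algebraic points
until they cover the compact space $\Sigma/W$, and compute a Lebesgue number.
By Theorem \ref{main}(1), each lift of such a chart to $Y$ is an open subset
of the link of $L\times X^y_t$, whose metric is computable by induction. So we
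can compute the distance and the midpoint of two points of $Y^\circ$ which are
given with a short path joining them. We can also find a nearly minimising
regular path between them. If $\tau<1$, there are finitely many lifted charts,
and a shortest path in a fine finite net approximates the distance in $Y$.

Let $\tau\geq1$. Storing polygons as regular paths, we can iterate the map $T$
of Lemma \ref{straight} to any accuracy, and \eqref{contraction} bounds the
number of iterations needed. As $(Y,h_t)$ is CAT(1), the limit is minimising.
Thus, from any regular path of length less than $\pi$, we can compute the
distance between its ends and a nearly minimising path.

Now let two points be given, with $s\in I$ and a small rational $\eta>0$.
Their names provide a path joining them. By Theorem \ref{shrink}(ii), we can
find a rational $t\geq s$ for which its length is less than $1$. Replace the
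path by one which minimises length up to $\eta$, and estimate that length
within $\eta$. If the estimate exceeds $\pi-10\eta$, stop: by monotonicity,
the $h_s$-distance is at least $\pi-12\eta$. Otherwise decrease $t$,
multiplying $1-t$ by $1+\eta$ without going below $s$. The path still has
length less than $\pi$, and we repeat until $t=s$. In finitely many steps we
know the minimum of $\pi$ and the $h_s$-distance within $12\eta$. This minimum
determines the distance in the cone $X_s$.
\end{proof}

\begin{theo}
\label{word}
In both settings (a) and (b), and for every $p$, the word problem in $G$ is
solvable.
\end{theo}

\begin{proof}
If $W$ is finite, $X$ is computable by Lemmas \ref{reduction} and
\ref{computable}. Every $g\neq1$ moves the base point by at least a fixed
$\varepsilon>0$, so we can decide whether $g=1$.

In setting (a), the open stars of the vertices cover $D$. Up to the action of
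$G$, they are finitely many charts in products of a cone $C_T$ with the cone
over a finite piecewise spherical complex. These products are computable, by
Lemma \ref{real}. A word representing $g$ gives an edge path in $D$ from the
vertex $\{1\}$ to the vertex $\{g\}$. Rescale $D$ so that this path has length
less than $\pi$, and iterate $T$ as above. Since $D$ is CAT(0), this computes
the distance between the two vertices, and decides whether they coincide.
\end{proof}

\section{Conjectures}

The algorithm computes geodesics, not only distances. This suggests the
following, which we have not proved.

\begin{conj}
The conjugacy problem is solvable in every Shephard group.
\end{conj}

Our arguments bypass the dual monoid, and they do not settle the conjectures
of \cite{B1} on Hurwitz orbits and lattices. Nor do they apply to the
conjecture of Brady and McCammond that the complex of non-crossing partitions
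is CAT(0) \cite{BM}. That complex is also the real locus of a branched cover
of $V/W$, the Lyashko--Looijenga cover. But some of its cone angles equal
$2\pi$ while others, above the same mirror, equal $3\pi$. The former would
drop below $2\pi$ as soon as $t>0$, so a different deformation is needed.

\end{document}
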